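# Biharmonic wave maps: small critical Sobolev data for $d\ge3$ and large data for $d=3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and scattering for biharmonic wave maps from $\mathbb R^{1+d}$, $d\ge3$, into any smooth compact manifold, for data that are small in the critical Sobolev space $\dot H^{d/2}\times\dot H^{d/2-2}$. In particular, small energy implies global regularity in the energy-critical dimension $d=4$. In dimension $d=3$ we prove global regularity with no smallness assumption.

## 1. Introduction

Let $N\subset\mathbb R^m$ be a smooth compact submanifold without boundary, and let $\pi(q)$ be the orthogonal projection onto $T_qN$. A *biharmonic wave map* is a map $u:\mathbb R\times\mathbb R^d\to N$ solving
$$\pi(u)\,(u_{tt}+\Delta^2u)=0,\qquad u[0]=(u_0,u_1),\tag{1.1}$$
where $u[t]=(u(t),u_t(t))$. Put $\mathcal H^s=\dot H^s\times\dot H^{s-2}$; these norms ignore additive constants. The energy $\frac12\|u[t]\|_{\mathcal H^2}^2$ is conserved, and $\mathcal H^{d/2}$ is scale invariant. We call data *classical* if $u_0(x)\in N$, $u_1(x)\in T_{u_0(x)}N$, and $\nabla u_0,u_1\in H^\infty=\bigcap_kH^k$.

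### Known results

- Herr, Lamm, Schmid and Schnaubelt [HLSS] proved local well-posedness at integer regularity $k>\lfloor d/2\rfloor+2$.
- Herr, Lamm and Schnaubelt [HLS] constructed global weak solutions into spheres.
- For $d=1,2$, Schmid [S2] proved global regularity for large smooth compactly supported data, extending work of Fan and Ozawa on spheres.
- For $d\ge3$, Schmid [S1, Theorem 1.1 and Corollary 1.2] proved global well-posedness of a class of analytic model systems for small data in the Besov space $\dot B^{d/2}_{2,1}\times\dot B^{d/2-2}_{2,1}$. He deduced global regularity for (1.1) when $N$ is uniformly analytic and the data are smooth, compactly supported and small in this Besov space. Scattering is not obtained there.

To my knowledge, [S1] is the best previous global regularity result for general data in dimensions $d\ge3$.

### New results

**Theorem 1.** Let $d\ge3$ and $s_*\ge d/2+3$. There are $\varepsilon,C>0$, depending only on $d,N,s_*$, with the following properties.

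**(i) Global regularity.** Classical data with $\|u[0]\|_{\mathcal H^{d/2}}<\varepsilon$ give a global smooth solution of (1.1), and
$$\sup_{t\in\mathbb R}\|u[t]\|_{\mathcal H^s}\le C\|u[0]\|_{\mathcal H^s},\qquad d/2\le s\le s_*.\tag{1.2}$$

**(ii) Rough data.** Fix $p\in N$ and let $\mathcal E=\mathcal H^{d/2}\cap\mathcal H^{d/2-1/4}$. Let $\mathcal D$ be the set of data with
$$u_0\in N\text{ a.e.},\quad \pi(u_0)u_1=u_1,\quad (u_0-p,u_1)\in\mathcal E,\quad \|u[0]\|_{\mathcal H^{d/2}}<\varepsilon,$$
with the metric of $\mathcal E$. The map $u[0]\mapsto(u-p,u_t)$ extends uniquely from the classical data in $\mathcal D$ to a continuous map $\mathcal D\to C_b(\mathbb R;\mathcal E)$. The extension is Lipschitz in the $\mathcal H^{d/2-1/4}$ norm. Its values are weak solutions of (1.1), and they satisfy (1.2).

**(iii) Scattering.** For each solution in (ii) there are solutions $u^\pm$ of $u^\pm_{tt}+\Delta^2u^\pm=0$ such that $\|u[t]-u^\pm[t]\|_{\mathcal H^{d/2}}\to0$ as $t\to\pm\infty$.

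**Theorem 2.** Let $d=3$. All classical data, of any size, give a global smooth solution of (1.1).

Theorem 1 replaces Besov smallness by Sobolev smallness, removes analyticity, and adds scattering. Besov smallness confines the map to a neighbourhood of one point, whereas Sobolev smallness does not. For example, $u_0$ may trace out any given smooth curve in $N$, because $\dot H^{d/2}\not\subset L^\infty$. The restriction $d\ge3$ is necessary for (1.2); see Section 9. Theorem 2 settles the remaining energy-subcritical dimension.

The theorems concern the geometric equation (1.1), not the non-geometric systems also treated in [S1]. In (ii), the $\mathcal H^{d/2-1/4}$ norm must be finite but need not be small, and uniqueness means uniqueness as a limit of smooth solutions.

### Method and credits

We rewrite (1.1) as a covariant cubic Schrödinger equation and then change gauge. The gauge is a version of Tao's renormalization [T], in a continuous form like that of Sterbenz–Tataru [ST]. It is used in the way the caloric gauge is used in [BIKT], which is also the model for statement (ii).

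The bilinear estimates come from mass conservation, as in the bilinear virial and div–curl methods of [PV], [WZ] and [IT]. Lemma 6 uses Meyer's multiplier argument. Theorem 2 combines the gauge with short-time Strichartz estimates as in [BGT] and a logarithmic Gronwall argument as in [BG].

## 2. Preliminaries

Until Section 9 we assume $d\ge3$. By time reversal we consider only $t\ge0$. Set
$$\gamma=\tfrac d2-1,\quad\sigma=\tfrac d2-2,\quad\eta=\tfrac14,\quad\mathcal L=\partial_t-i\Delta,\quad\Theta=u_t+i\Delta u.$$
Then $\|\Theta(t)\|_{\dot H^{s-2}}\sim\|u[t]\|_{\mathcal H^s}$. The letter $F$ denotes various smooth functions determined by $N$. Norms of vectors and matrices are taken entrywise. Unless stated otherwise, implicit constants do not depend on the solution or the time interval.

Fix a real radial $\chi\in C_c^\infty(\{|\xi|<2\})$ equal to $1$ on the unit ball. For $h\in\mathbb R$ and $k\in\mathbb Z$ put
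$$P_{\le h}=\chi(2^{-h}D),\qquad P_k=P_{\le k}-P_{\le k-1},\qquad\mathcal A_k=\{2^{k-1}\le|\xi|\le2^{k+1}\}.$$
When no confusion is possible we write $f_k=P_kf$ and $f_{\le h}=P_{\le h}f$. The *spectrum* of a function is the support of its spatial Fourier transform. Bony's decomposition is
$$fg=T_fg+T_gf+\sum_{|j-j'|\le3}f_jg_{j'},\qquad T_fg=\sum_lf_{\le l-4}\,g_l .$$

Besides standard Littlewood–Paley theory, we use four cited results.

- **Strichartz estimates** [KT]. If $2\le q\le\infty$ and $2/q+d/r=d/2$, then $\|f\|_{L^q_tL^r_x}\lesssim\|f(t_0)\|_2+\|\mathcal Lf\|_{L^1_tL^2_x}$.
- **Christ–Kiselev lemma** [CK]. An integral operator in time that is bounded from Banach-valued $L^2_t$ to Banach-valued $L^4_t$ stays bounded when its kernel is restricted to $t'<t$.
- **Refined Sobolev inequality** of Gérard–Meyer–Oru (see [BCD, Chapter 2]): $\|f\|_4^2\lesssim\|\nabla f\|_2\sup_k2^{-k}\|f_k\|_\infty$.
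- **Local theory** [HLSS, Theorem 1.1]. For an integer $k>\lfloor d/2\rfloor+2$, compatible data with $(\nabla u_0,u_1)\in H^{k-1}\times H^{k-2}$ have a unique maximal solution with $u-u_0\in C([0,T_*);H^k)\cap C^1([0,T_*);H^{k-2})$. If $T_*<\infty$, then $\int_0^{T_*}(\|\nabla u\|_\infty^{2k}+\|u_t\|_\infty^{2k})\,dt=\infty$.

For classical data, $T_*$ is therefore independent of $k$, and $u-u_0\in C^\infty([0,T_*);H^\infty)$. By Sobolev's inequality, $u$ tends to a fixed point $p\in N$ at spatial infinity.

Differentiating $\pi(u)\partial u=\partial u$ shows that the normal part of $u_{tt}+\Delta^2u$ is a sum of terms containing at least two differentiated factors of $u$. Hence
$$\mathcal L\Theta=u_{tt}+\Delta^2u\in C([0,T_*);L^1\cap H^\infty).\tag{2.1}$$
Note that $L^1\cap H^\infty\subset\dot H^a$ for every $a>-d/2$.

## 3. The covariant equation and the gauge

In this section $u$ is a classical solution of any size. We write $\partial_0=\partial_t$, let $\alpha$ run over $0,\dots,d$, and sum over repeated spatial indices $j$.

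### The covariant equation

Extend $\pi$ to a smooth, compactly supported, symmetric matrix function on $\mathbb R^m$. Define the antisymmetric matrix-valued forms
$$\omega=\pi\,d\pi-d\pi\,\pi,\qquad\mathcal R=d\omega+\omega\wedge\omega .$$
For any smooth map $v$ into $\mathbb R^m$, the connection $\partial_\alpha+\omega_v(\partial_\alpha v)$ has curvature $\mathcal R_v(\partial_\alpha v,\partial_\beta v)$. Let $D_\alpha$ be this connection for $v=u$, and abbreviate $\pi=\pi(u)$. Since $\pi(\partial_\alpha\pi)\pi=0$, we have $D_\alpha=\pi\partial_\alpha$ on tangent fields.

Write $\Delta u=\tau+\nu$, where $\tau=D_j\partial_ju$ is tangent and $\nu=(\partial_j\pi)\partial_ju$ is normal. Differentiating $\pi\tau=\tau$ and $\pi\nu=0$ gives
$$\pi\Delta\tau=D_jD_j\tau-(\partial_j\pi)(\partial_j\pi)\tau,\qquad\pi\Delta\nu=-2(\partial_j\pi)\partial_j\nu-(\Delta\pi)\nu .$$
Thus (1.1) and the identity $D_t\partial_ju=D_ju_t$ give
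$$\begin{aligned}D_tu_t&=-D_jD_j\tau+(\partial_j\pi)(\partial_j\pi)\tau+2(\partial_j\pi)\partial_j\nu+(\Delta\pi)\nu,\\ D_t\tau&=D_jD_ju_t+\mathcal R_u(u_t,\partial_ju)\partial_ju .\end{aligned}$$
Put $\Psi=u_t+i\tau$ and $z=(u_t,\nabla^2u,\nabla u\otimes\nabla u)$. We obtain
$$(D_t-iD_jD_j)\Psi=\sum F(u)\,\nabla u\,\nabla u\,z .\tag{3.1}$$
Here and below, such schematic expressions are finite sums of products of entries.

### The gauge

Let $v^h=P_{\le h}u$ and $\dot v^h=\partial_hv^h$. The function $\dot v^h$ has spectrum in $\{2^h\le|\xi|\le2^{h+1}\}$. On a compact time interval, $\dot v^h$ and each of its space-time derivatives are $O(2^{-|h|/2})$ in $L^\infty$, with constants depending on $u$. Hence the ODE
$$\partial_hU^h=-\omega_{v^h}(\dot v^h)\,U^h,\qquad U^{-\infty}=\mathrm{Id},\tag{3.2}$$
has a smooth $SO(m)$-valued solution. It converges uniformly, with all derivatives, as $h\to\pm\infty$.

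Define $A^h_\alpha=(U^h)^T(\partial_\alpha+\omega_{v^h}(\partial_\alpha v^h))U^h$. By (3.2), the $h$-component of the transformed connection vanishes. The curvature formula therefore reads
$$\partial_hA^h_\alpha=(U^h)^T\mathcal R_{v^h}(\dot v^h,\partial_\alpha v^h)U^h,\qquad A_\alpha^{-\infty}=0.\tag{3.3}$$

Let $U$ and $A_\alpha$ be the limits at $h=+\infty$. Put $A=(A_1,\dots,A_d)$ and $\psi=U^T\Psi$. Then
$$\Theta=U\psi+i\nu,\qquad\mathcal L\psi=2iA\cdot\nabla\psi+\sum G\,\zeta .\tag{3.4}$$
Each $\zeta$ is an entry of $z$ or $\psi$. Each $G$ is a constant multiple of an entry of
$$A_0,\qquad\operatorname{div}A,\qquad A\cdot A,\qquad\text{or}\qquad F(u,U)\nabla u\,\nabla u .$$
On compact time intervals, (3.3) gives $A_\alpha\in L^\infty_tH^\infty$. Hence $\mathcal L\psi\in L^\infty_t(L^1\cap H^\infty)$ there.

### Symbols

Call a family $K^h(t,x)$ a *symbol* if $|\nabla^nK^h|\le C_n2^{nh}$ for all $n\ge0$ and $h\in\mathbb R$, with $C_n$ independent of the solution. Smooth functions of symbols are symbols. Since $N$ is compact, $v^h$, $\dot v^h$ and $2^{-h}\nabla v^h$ are symbols.

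The families $U^h$ and $2^{-h}A^h$ are also symbols. Indeed, suppose the bounds for $U^h$ hold up to order $n$. Integrating (3.3) gives $|\nabla^{n'}A^h|\lesssim2^{(n'+1)h}$ for $n'\le n$. The identity $\partial_jU^h=U^hA^h_j-\omega_{v^h}(\partial_jv^h)U^h$ then gives the bound of order $n+1$.

Integrating the $h$-derivatives of $F(v^h,U^h)$, $A_\alpha^h$ and $A^h\cdot A^h$, we get
$$\begin{gathered}F(u,U)-F(p,\mathrm{Id})=\int K^h\dot v^h\,dh,\\ A_\alpha=\int K^h\dot v^h\,\partial_\alpha v^h\,dh,\qquad A\cdot A=\int K^h(2^h\dot v^h)\nabla v^h\,dh .\end{gathered}\tag{3.5}$$
Each $K^h$ here is a fixed smooth function of $(v^h,U^h,2^{-h}A^h)$, and so is a symbol.

## 4. Function spaces

We work on $I\times\mathbb R^d$, where $I$ is a compact interval with left endpoint $t_0$. Put $r=2d/(d-1)$ and
$$\|f\|_S=\sup_{t\in I}\|f(t)\|_2+\|f\|_{L^4_tL^r_x}.$$
Hölder's inequality gives $\|fg\|_{L^2_{t,x}}\le\|f\|_{L^4_tL^{2d}_x}\|g\|_S$.

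For scalar $g\in C^1(I;H^\infty)$ define
$$[g]^2=\|g\|_S^2+\sup_y\int_I\int|g(t,x+y)|\,|\mathcal Lg(t,x)|\,dx\,dt .$$
This quantity is homogeneous and translation invariant, and $[\varphi*g]\le\|\varphi\|_1[g]$ for spatial convolutions. We never use a triangle inequality for it. Also put
$$B_R(f,g)=\int_I\iint_{|x-y|\le R}|g(t,x)|^2|f(t,y)|^2\,dx\,dy\,dt .$$

**Lemma 3.** Let $\lambda>0$. If $g$ has spectrum in $\{\xi_1\ge2\lambda\}$ and $f$ has spectrum in $\{|\xi_1|\le\lambda\}$, then $B_R(f,g)\lesssim R\lambda^{-1}[f]^2[g]^2$.

*Proof.* Write $x=(x_1,x')$, and set $\mu_g=\int|g|^2dx'$ and $J_g=2\operatorname{Im}\int\bar g\,\partial_1g\,dx'$. Then
$$\partial_t\mu_g+\partial_1J_g=2\operatorname{Re}\int\bar g\,\mathcal Lg\,dx',$$
and likewise for $f$. Consider $M(t)=\iint_{x_1>y_1}\mu_g(t,x_1)\mu_f(t,y_1)\,dx_1dy_1$. It satisfies $0\le M\le[f]^2[g]^2$ and
$$M'=\int(J_g\mu_f-\mu_gJ_f)\,dx_1+e(t),\qquad\|e\|_{L^1(I)}\le4[f]^2[g]^2 .$$
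The function $w(x_1,x',y')=g(x_1,x')\overline{f(x_1,y')}$ has $x_1$-frequencies at least $\lambda$. By Plancherel,
$$\int(J_g\mu_f-\mu_gJ_f)\,dx_1=2\operatorname{Im}\int\bar w\,\partial_1w\ge2\lambda\int\mu_g\mu_f\,dx_1 .$$
Hence $\int_I\int\mu_g\mu_f\lesssim\lambda^{-1}[f]^2[g]^2$. Apply this to the translates $g(\cdot+ae_1)$ and integrate over $|a|\le R$. ∎

Let $\mathcal W_l$ be the set of $g\in C^1(I;H^\infty)$ with spectrum in $\mathcal A_l$ and $[g]\le1$. For $j\in\mathbb R$ and $k\in\mathbb Z$ define
$$\begin{aligned}\|f\|_{X_j}&=\|f\|_S+\sup_{l\in\mathbb Z,\ R>0,\ g\in\mathcal W_l}\left(\frac{2^{\max(j,l)}\,B_R(f,g)}{R\,(1+2^{\min(j,l)}R)}\right)^{1/2},\\ \|f\|_{\mathcal K_k}&=\sup_{g\in\mathcal W_k}\|fg\|_{L^2_{t,x}},\\ \|f\|_{Y_k}&=\inf\big\{\|W\|_{\mathcal K_k}\|H\|_{L^2_{t,x}}:\ W,H\ge0,\ |f|\le WH\big\}.\end{aligned}$$
No frequency localization of $f$ is required. All three quantities are translation invariant and monotone in $|f|$. Directly from the definitions,
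$$\|f\|_{X_k}\le2^{|j-k|/2}\|f\|_{X_j},\qquad\|f\|_{\mathcal K_k}\le\|f\|_{L^4_tL^{2d}_x}.\tag{4.1}$$

The norms $X_j$ and $\mathcal K_k$ are built from weighted $L^2$ norms and Lebesgue norms with exponents at least $2$. So both satisfy Minkowski's inequality, and
$$\big\|(|\varphi|*|f|^2)^{1/2}\big\|\lesssim\|\varphi\|_1^{1/2}\|f\|.\tag{4.2}$$

We also have $\|(\sum W_n^2)^{1/2}\|_{\mathcal K_k}^2\le\sum\|W_n\|^2_{\mathcal K_k}$. Normalize $\|W_n\|_{\mathcal K_k}=\|H_n\|_{L^2}$ and apply Cauchy–Schwarz to $\sum W_nH_n$. This shows that $Y_k$ satisfies the countable triangle inequality. Cauchy–Schwarz and (4.2) similarly give $\|\varphi*f\|_{Y_k}\lesssim\|\varphi\|_1\|f\|_{Y_k}$.

**Lemma 4.**

(a) If $f\in C^1(I;H^\infty)$ has spectrum in $\mathcal A_k$, then
$$\|f\|_{X_k}\lesssim[f]\lesssim\|f(t_0)\|_2+\min\big(\|\mathcal Lf\|_{Y_k},\|\mathcal Lf\|_{L^1_tL^2_x}\big).$$

(b) If $f$ has spectrum in $\{|\xi|\le2^{j+1}\}$ and $0\le\theta\le d/2$, then for all $k$
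$$\|f\|_{\mathcal K_k}\lesssim2^{j(\frac{d-1}2-\theta)}\,2^{k(\theta-\frac12)}\|f\|_{X_j}.$$

*Proof.* (a) Let $g\in\mathcal W_l$. Young's inequality, with the indicator of the ball in $L^{d/2}$, gives $B_R(f,g)\lesssim R^2\|f\|_S^2$. This suffices when $|k-l|$ is bounded by a constant depending on $d$.

Otherwise put $n=\max(k,l)$. Use smooth multipliers to split the higher-frequency function into $2d$ pieces, with spectra in the half-spaces $\{\pm\xi_\iota\ge2^{n-2}/\sqrt d\}$, $1\le\iota\le d$. Their kernels are uniformly bounded in $L^1$. Lemma 3 gives $B_R(f,g)\lesssim R2^{-n}[f]^2$. This proves the first inequality.

For the second, let $|\mathcal Lf|\le WH$, and let $\mathbf 1_k$ be the Fourier projection onto $\mathcal A_k$. Strichartz gives $[e^{it\Delta}\mathbf 1_k\phi]\lesssim\|\phi\|_2$. Hence $\|We^{it\Delta}\mathbf 1_k\phi\|_{L^2_{t,x}}\lesssim\|W\|_{\mathcal K_k}\|\phi\|_2$. By duality,
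$$\Big\|\int_Ie^{-it\Delta}\mathbf 1_k(W\tilde H)\,dt\Big\|_2\lesssim\|W\|_{\mathcal K_k}\|\tilde H\|_{L^2_{t,x}}\quad\text{for all }\tilde H.\tag{4.3}$$
Write $\mathcal Lf=W\tilde H$ with $|\tilde H|\le H$. Duhamel's formula, (4.3), Strichartz and Christ–Kiselev give $\|f\|_S\lesssim\|f(t_0)\|_2+\|\mathcal Lf\|_{Y_k}$.

By the definition of $\mathcal K_k$, the second term in $[f]^2$ is at most $[f]\,\|\mathcal Lf\|_{Y_k}$. Since $[f]<\infty$, the $Y_k$ bound follows. The $L^1_tL^2_x$ bound follows from Strichartz and Hölder.

(b) Let $g\in\mathcal W_k$ and $R=2^{-\min(j,k)}$. A function $w$ with spectrum in $\{|\xi|\le2/R\}$ satisfies
$$|w|^2\lesssim\big(R^{-d}(1+|\cdot|/R)^{-d-1}\big)*|w|^2.$$
Apply this to the lower-frequency one of $f,g$, and cover $\mathbb R^d$ by balls of radius $R$. Since $\mathcal W_k$ is translation invariant,
$$\|fg\|_{L^2_{t,x}}^2\lesssim R^{-d}\sup_{\tilde g\in\mathcal W_k}B_R(f,\tilde g)\lesssim2^{(d-1)\min(j,k)-\max(j,k)}\|f\|_{X_j}^2 .$$
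This is the claim with $\theta=0$ if $j\le k$, and with $\theta=d/2$ if $j\ge k$. In each case the other values of $\theta$ give weaker bounds. ∎

Let $\|f\|_{X^a}$, $\|f\|_{Y^a}$ and $[f]_a$ be the $\ell^2(\mathbb Z)$ norms of $2^{ak}\|f_k\|_{X_k}$, $2^{ak}\|f_k\|_{Y_k}$ and $2^{ak}[f_k]$, respectively. Put $V^a=L^2_t\dot H^a$. Then
$$\|f\|_{L^\infty_t\dot H^a}\lesssim\|f\|_{X^a}\lesssim[f]_a\lesssim\|f(t_0)\|_{\dot H^a}+\min\big(\|\mathcal Lf\|_{Y^a},\|\mathcal Lf\|_{L^1_t\dot H^a}\big).\tag{4.4}$$
We allow $I$ to be a single point, in which case $X^a=\dot H^a$. Restricting $g$ to a subinterval does not increase $[g]$. Therefore the $X^a$ norm on the union of two adjacent intervals is at most the sum of the two norms.

## 5. Multilinear estimates

For scales $E,E',E''$ among $X,V,Y$, we write $E^a\cdot E'^{\,b}\subset E''^{\,c}$ to mean that
$$\|fg\|_{E''^{\,c+\kappa}}\lesssim\|f\|_{E^{a+\kappa}}\|g\|_{E'^{\,b}}+\|f\|_{E^a}\|g\|_{E'^{\,b+\kappa}}\qquad(0\le\kappa\le s_*).$$
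Factors are assumed to equal the sum of their dyadic pieces, except for $f$ in the case $a=d/2$ of (a) below.

**Lemma 5.**

(a) $X^a\cdot X^b\subset X^{a+b-d/2}$ if $a\le d/2$, $b<d/2$ and $a+b>1/2$. When $a=d/2$, replace $\|f\|_{X^a}$ by $\|f\|_{X^a}+\|f\|_{L^\infty}$.

(b) $X^a\cdot X^b\subset V^{a+b-\gamma}$ if $a,b\le\gamma$ and $a+b>0$.

(c) $V^a\cdot X^b\subset Y^{a+b-\gamma}$ if $a,b\le\gamma$ and $a+b>-1/2$. For $fg-T_fg$ in place of $fg$, the condition $a\le\gamma$ is not needed.

*Proof.* Bernstein's inequality gives $\|f_{\le l}\|_{L^\infty}\lesssim2^{l(d/2-a)}\|f\|_{X^a}$ for $a<d/2$. Together with the Littlewood–Paley inequality it also gives, for $a\le\gamma$,
$$\|f_{\le l}\|_{L^4_tL^{2d}_x}\lesssim2^{l(\gamma-a)}\|f\|_{X^a},\qquad\|f_{\le l}\|_{L^2_tL^d_x}\lesssim2^{l(\gamma-a)}\|f\|_{V^a}.\tag{5.1}$$

*Paraproducts.* The $l$-th term of $T_fg$ or $T_gf$ contributes only to frequencies $k$ with $|k-l|\le2$. In (a), put the low-frequency factor in $L^\infty$ and use (4.1). In (b), put it in $L^4_tL^{2d}_x$.

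In (c), choose $W=|f_{\le l-4}|^{1/2}$ for $T_fg$ and $W=|g_{\le l-4}|$ for $T_gf$. By (4.1),
$$\|f_{\le l-4}\,g_l\|_{Y_k}\le\|f_{\le l-4}\|_{L^2_tL^d_x}\|g_l\|_S,\qquad\|f_l\,g_{\le l-4}\|_{Y_k}\le\|f_l\|_{L^2_{t,x}}\|g_{\le l-4}\|_{L^4_tL^{2d}_x}.$$
The low-frequency bounds now give all the paraproduct estimates. The upper bound on $a$ is used only for $T_fg$.

*Comparable frequencies.* Let $|j-j'|\le3$; only $k\le j+6$ contributes. If $\varphi$ is the kernel of $P_k$, Cauchy–Schwarz gives
$$|P_k(f_jg_{j'})|\lesssim2^{kd/2}\|f_j(t)\|_2\,(|\varphi|*|g_{j'}|^2)^{1/2}.$$
With (4.1) and (4.2), this proves the first of the following bounds:
$$\begin{aligned}\|P_k(f_jg_{j'})\|_{X_k}&\lesssim2^{kd/2}2^{(j-k)/2}\|f_j\|_{X_j}\|g_{j'}\|_{X_{j'}},\\ \|P_k(f_jg_{j'})\|_{L^2_{t,x}}&\lesssim2^{k\gamma}\|f_j\|_S\|g_{j'}\|_S,\\ \|P_k(f_jg_{j'})\|_{Y_k}&\lesssim2^{k\gamma}2^{(k-j)/2}\|f_j\|_{L^2_{t,x}}\|g_{j'}\|_{X_{j'}} .\end{aligned}$$
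The second is Bernstein's inequality from $L^{r/2}$ to $L^2$. The third uses $W=|g_{j'}|$ and Lemma 4(b) with $\theta=d/2$.

After inserting the weights, the three bounds carry the factor $2^{(k-j)(c+\kappa)}$, with $c=a+b-\frac12$, $a+b$ and $a+b+\frac12$ respectively. In each case $c>0$, so Schur's test finishes the proof. ∎

The next lemma handles the integrals in (3.5).

**Lemma 6.** Let $K^h$ be a symbol and let $f^h$ have spectrum in $\{|\xi|\le2^{h+1}\}$. Put
$$\langle f\rangle_a^2=\int2^{2ah}\|f^h\|_{X_h}^2\,dh,\qquad Q=\int K^hf^h\,g_{\le h}\,dh .$$

(a) $\|\int K^hf^h\,dh\|_{X^a}\lesssim\langle f\rangle_a$ for $a>1/2$.

(b) $\|Q\|_{V^{a+b-\gamma}}\lesssim\langle f\rangle_a\|g\|_{X^b}$ for $b\le\gamma<a+b$.

(c) $\|T_Q\nabla\phi\|_{Y^{c-\theta-\theta'}}\lesssim\langle f\rangle_{d/2-\theta}\,\|g\|_{X^{\gamma-\theta'}}\,[\phi]_c$ for $\theta,\theta'\in\{0,\eta\}$ and $c\in\mathbb R$.

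*Proof.* Let $w$ have spectrum in $\{|\xi|\le2^{h+2}\}$. In $X_h$ or in any Lebesgue norm, the Leibniz rule gives $\|\nabla^n(K^hw)\|\lesssim_n2^{nh}\|w\|$. Hence
$$\|P_k(K^hw)\|\lesssim_n\min(1,2^{n(h-k)})\|w\|.\tag{5.2}$$
Part (a) follows from (5.2), (4.1) and Schur's test. For (b), use (5.2) in $L^2_{t,x}$ with $w=f^hg_{\le h}$. By (5.1), $\|w\|_{L^2_{t,x}}\lesssim2^{h(\gamma-b)}\|g\|_{X^b}\|f^h\|_{X_h}$, and Schur's test applies again.

For (c), Lemma 4(b) gives
$$\begin{aligned}\|f^h\|_{\mathcal K_k}&\lesssim2^{k(\theta-\frac12)}\,2^{-h/2}\,2^{h(\frac d2-\theta)}\|f^h\|_{X_h},\\ \|g_{\le h}\|_{\mathcal K_k}&\lesssim2^{k(\theta'-\frac12)}\sum_{j\le h+2}2^{j/2}\,2^{j(\gamma-\theta')}\|g_j\|_{X_j}.\end{aligned}$$
Let $\Lambda=\langle f\rangle_{d/2-\theta}\|g\|_{X^{\gamma-\theta'}}$. By Cauchy–Schwarz and Schur's test,
$$\big\||Q|^{1/2}\big\|_{\mathcal K_k}^2\lesssim\int\|f^h\|_{\mathcal K_k}\|g_{\le h}\|_{\mathcal K_k}\,dh\lesssim2^{k(\theta+\theta'-1)}\Lambda .$$
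By (4.2), the same bound holds for $W=|Q_{\le l-4}|^{1/2}$. So for $|k-l|\le2$,
$$\|Q_{\le l-4}\nabla\phi_l\|_{Y_k}\lesssim\|W\|_{\mathcal K_k}\|W\nabla\phi_l\|_{L^2_{t,x}}\lesssim\|W\|_{\mathcal K_k}\|W\|_{\mathcal K_l}\,2^l[\phi_l]\lesssim2^{l(\theta+\theta')}\Lambda\,[\phi_l].$$
Square summation gives (c). ∎

## 6. Proof of Theorem 1(i)

Let $I=[0,T]$ with $T<T_*$, and let $0\le\kappa\le s_*-d/2$. Put
$$M_\kappa=\|\Theta\|_{X^{\sigma+\kappa}}\sim\|u\|_{X^{d/2+\kappa}}+\|u_t\|_{X^{\sigma+\kappa}},\qquad\delta=M_0 .$$
These quantities are finite by (2.1) and (4.4). Suppose for now that $\delta\le1$.

**Comparison of $\psi$ and $\Theta$.** We have $\langle\dot v\rangle_{d/2+\kappa}\lesssim M_\kappa$. So (3.5) and Lemma 6(a) give
$$\|F(u,U)\|_{X^{d/2+\kappa}}\lesssim M_\kappa .$$
Lemma 5(a), with $(a,b)=(d/2,\gamma)$ and then $(\gamma,\gamma)$, gives
$$\|F(u,U)\nabla u\|_{X^{\gamma+\kappa}}\lesssim M_\kappa,\qquad\|F(u,U)\nabla u\,\nabla u\|_{X^{\sigma+\kappa}}\lesssim\delta M_\kappa .\tag{6.1}$$
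The second bound covers $\nu$ and $\nabla u\otimes\nabla u$. Now apply Lemma 5(a) with $(a,b)=(d/2,\sigma)$ to $\psi=U^T(\Theta-i\nu)$ and to $\Theta=U\psi+i\nu$. This yields
$$\|\psi\|_{X^{\sigma+\kappa}}+\|z\|_{X^{\sigma+\kappa}}\lesssim M_\kappa,\qquad M_\kappa\lesssim\|\psi\|_{X^{\sigma+\kappa}}+\delta M_\kappa .\tag{6.2}$$
On the interval $\{0\}$, (6.2) gives $\|\psi(0)\|_{\dot H^{\sigma+\kappa}}\lesssim\|u[0]\|_{\mathcal H^{d/2+\kappa}}$. Since $\mathcal L\psi\in L^\infty_t(L^1\cap H^\infty)$, (4.4) shows that $[\psi]_{\sigma+\kappa}<\infty$.

**The coefficients in (3.4).** We claim that
$$\|A\|_{V^{d/2+\kappa}}+\|G\|_{V^{\gamma+\kappa}}\lesssim\delta M_\kappa .\tag{6.3}$$
For $A$, $A_0$ and $A\cdot A$, use (3.5) and Lemma 6(b) with $(a,b)=(d/2+\kappa,\gamma)$, $(d/2+\kappa,\sigma)$ and $(\gamma+\kappa,\gamma)$, respectively. The bound for $A$ implies the bound for $\operatorname{div}A$. For $F(u,U)\nabla u\,\nabla u$, use (6.1) and Lemma 5(b) with $a=b=\gamma$.

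**The a priori estimate.** Lemma 6(c) with $\theta=\theta'=0$ bounds $T_A\nabla\psi$. Lemma 5(c) bounds $A\cdot\nabla\psi-T_A\nabla\psi$ with $(a,b)=(d/2,\sigma-1)$, and bounds $G\zeta$ with $(a,b)=(\gamma,\sigma)$. In both cases $a+b=d-3\ge0$. Therefore
$$\|\mathcal L\psi\|_{Y^{\sigma+\kappa}}\lesssim\delta^2\big([\psi]_{\sigma+\kappa}+M_\kappa\big).$$
Combine this with (4.4) and (6.2), and absorb the small terms. We find $\delta_0=\delta_0(d,N,s_*)>0$ such that $\delta\le\delta_0$ implies
$$M_\kappa+[\psi]_{\sigma+\kappa}+\|\mathcal L\psi\|_{Y^{\sigma+\kappa}}\le C_1\|u[0]\|_{\mathcal H^{d/2+\kappa}} .\tag{6.4}$$

**Bootstrap.** Fix $T_1<T_*$. By (2.1), we can divide $[0,T_1]$ into finitely many intervals $J$ with $\|\mathcal L\Theta\|_{L^1(J;\dot H^\sigma)}\le\varepsilon$.

Suppose (6.4) holds on $[0,T]$, where $T$ is the left endpoint of one such $J$. This is true for $T=0$ if $\varepsilon$ is small. By (4.4), $\|\Theta\|_{X^\sigma(J)}\lesssim(C_1+1)\varepsilon$. By subadditivity, $\delta\le C_2\varepsilon$ on $[0,T]\cup J$, where $C_2$ depends only on $d,N,s_*$. If $C_2\varepsilon\le\delta_0$, then (6.4) holds on this longer interval with the same constant $C_1$.

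By induction, (6.4) holds for all $T<T_*$. The cases $\kappa=0$ and $\kappa=3$ bound $\|\nabla u\|_\infty+\|u_t\|_\infty$ uniformly. Hence $T_*=\infty$, and (1.2) follows. ∎

## 7. Proof of Theorem 1(ii) and (iii)

### 7.1 Differences

Let $u,\tilde u$ be solutions with classical data in $\mathcal D$. For a quantity $f$ built from $u$, write $\mathsf df=f-\tilde f$. On $I=[0,T]$ put $\rho=\|\mathsf d\Theta\|_{X^{\sigma-\eta}}$. This is finite by (2.1) and (4.4). We show that, for small $\varepsilon$,
$$\rho\lesssim\|u[0]-\tilde u[0]\|_{\mathcal H^{d/2-\eta}}.\tag{7.1}$$

Call a family a *difference symbol* if it is $\rho\,2^{\eta h}$ times a symbol. By Bernstein's inequality, $\mathsf dv^h$, $\mathsf d\dot v^h$ and $2^{-h}\nabla\mathsf dv^h$ are difference symbols. By (3.2),
$$\partial_h\big((\tilde U^h)^TU^h\big)=-(\tilde U^h)^T\,\mathsf d\big(\omega_{v^h}(\dot v^h)\big)\,U^h .$$
The right side is a difference symbol by the mean value formula. Since $\eta>0$, integration from $-\infty$ shows that $\mathsf dU^h$ is one too. By (3.3), so is $2^{-h}\mathsf dA^h$. Hence so is $\mathsf dK^h$ for every $K^h$ in (3.5).

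It follows that the difference of each integral in (3.5) is a sum of integrals of the same form, with exactly one of these changes:

- $\dot v^h$ is replaced by $\rho\,2^{\eta h}\dot v^h$ or by $\mathsf d\dot v^h$. Both families satisfy $\langle\,\cdot\,\rangle_{d/2-\eta}\lesssim\rho$.
- $\partial_\alpha v^h$ is replaced by $P_{\le h}\partial_\alpha\mathsf du$.

The remaining factors may come from either solution. Lemma 6 and (6.4) now give
$$\begin{gathered}\|\mathsf dF(u,U)\|_{X^{d/2-\eta}}\lesssim\rho,\\ \|\mathsf dA\|_{V^{d/2-\eta}}+\|\mathsf dA_0\|_{V^{\gamma-\eta}}+\|\mathsf d(A\cdot A)\|_{V^{\gamma-\eta}}\lesssim\varepsilon\rho,\\ \|T_{\mathsf dA}\nabla\psi\|_{Y^{\sigma-\eta}}+\|T_{\tilde A}\nabla\mathsf d\psi\|_{Y^{\sigma-\eta}}\lesssim\varepsilon^2\big(\rho+[\mathsf d\psi]_{\sigma-\eta}\big).\end{gathered}$$

For each product treated by Lemma 5 in Section 6, write $\mathsf d(fg)=(\mathsf df)g+\tilde f\,\mathsf dg$. Apply the same part of the lemma with $\kappa=0$, lowering the index of the differenced factor by $\eta$.

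This is allowed. In Section 6 the sums $a+b$ were at least $d-2$ in parts (a) and (b), and equal to $d-3$ in part (c). They are now at least $3/4$ and $-1/4$, respectively. We obtain, in order,
$$\begin{gathered}\|\mathsf d(F\nabla u)\|_{X^{\gamma-\eta}}\lesssim\rho,\qquad\|\mathsf d(F\nabla u\,\nabla u)\|_{X^{\sigma-\eta}}+\|\mathsf dG\|_{V^{\gamma-\eta}}\lesssim\varepsilon\rho,\\ \|\mathsf d\psi\|_{X^{\sigma-\eta}}+\|\mathsf dz\|_{X^{\sigma-\eta}}\lesssim\rho\lesssim\|\mathsf d\psi\|_{X^{\sigma-\eta}}+\varepsilon\rho,\\ \|\mathcal L\,\mathsf d\psi\|_{Y^{\sigma-\eta}}\lesssim\varepsilon^2\big(\rho+[\mathsf d\psi]_{\sigma-\eta}\big).\end{gathered}$$
On the interval $\{0\}$, the second line bounds $\|\mathsf d\psi(0)\|_{\dot H^{\sigma-\eta}}$ by the right side of (7.1). As before, $[\mathsf d\psi]_{\sigma-\eta}$ is finite. Then (4.4) and absorption prove (7.1).

Taking $\tilde u\equiv p$ and using (2.1), we see in particular that $(u-p,u_t)\in C_b(\mathbb R;\mathcal E)$.

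### 7.2 Continuity in the critical norm

**Lemma 7.** Suppose $w^n$ converges in $\mathcal E$, and that functions $\phi^n$ on $I\times\mathbb R^d$ satisfy
$$\|\phi^n(\cdot+y)-\phi^{n'}\|_{X^{\sigma-\eta}}\lesssim\|w^n(\cdot+y)-w^{n'}\|_{\mathcal H^{d/2-\eta}}\quad\text{for all }n,n',y .$$
Then $\phi^n$ is Cauchy in $X^\sigma$, at a rate independent of $I$.

*Proof.* The kernel $\varphi$ of $P_{k-1}+P_k+P_{k+1}$ has mean zero. Hence $\phi_k=\int\varphi(y)(\phi_k(\cdot-y)-\phi_k)\,dy$. Also $\int|\varphi|^2|y|^{d+2\eta}dy\sim2^{-2\eta k}$. Cauchy–Schwarz and summation in $k$ give
$$\|\phi\|_{X^\sigma}^2\lesssim\int\|\phi(\cdot+y)-\phi\|_{X^{\sigma-\eta}}^2\frac{dy}{|y|^{d+2\eta}} .$$
Apply this to $\phi^n-\phi^{n'}$. The region $|y|>R$ contributes $O(R^{-2\eta}\|w^n-w^{n'}\|^2_{\mathcal H^{d/2-\eta}})$. The region $|y|\le R$ contributes at most a constant times
$$\sup_n\int_{|y|\le R}\|w^n(\cdot+y)-w^n\|_{\mathcal H^{d/2-\eta}}^2\frac{dy}{|y|^{d+2\eta}} .$$
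By Plancherel, the same integral over all $y$ is a constant multiple of $\|w^n\|^2_{\mathcal H^{d/2}}$. Since $w^n$ converges in $\mathcal H^{d/2}$, the supremum tends to $0$ as $R\to0$. ∎

### 7.3 Rough solutions

**Density of classical data.** We mollify and project, as in the approximation argument of Schoen and Uhlenbeck. Given data in $\mathcal D$, set
$$(f^n-p,g^n)=\chi(x/R_n)\,P_{\le n}(u_0-p,u_1).$$
For fixed $n$, the cutoffs converge in $\mathcal H^{d/2-\eta}$ as $R_n\to\infty$, and they stay bounded in every higher Sobolev norm. So if $R_n$ grows fast enough, $(f^n-p,g^n)\to(u_0-p,u_1)$ in $\mathcal E$. The convergence also holds in $\mathcal H^s$, $d/2\le s\le s_*$, if the data belong to that space.

Poincaré's inequality gives $\operatorname{dist}(P_{\le n}u_0,N)\lesssim\|\nabla u_0\|_{L^d}\lesssim\varepsilon$. Moreover $P_{\le n}u_0\to p$ at spatial infinity. Hence $f^n$ takes values in a fixed tubular neighbourhood of $N$ when $R_n$ is large.

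Let $\Pi$ be the nearest-point projection on this neighbourhood, extended smoothly to $\mathbb R^m$. Put $\Gamma(f,g)=(\Pi(f),\pi(\Pi(f))g)$. Then $(u_0^n,u_1^n)=\Gamma(f^n,g^n)$ are classical data.

On a one-point interval, Lemma 6(a) gives the Moser estimate $\|F(f)\|_{\dot H^s}\lesssim\|f\|_{\dot H^s}$ for bounded $f$ and $s\ge d/2$. Combine it with the mean value formula and Lemma 5(a). This shows that $\Gamma$ is Lipschitz in $\mathcal H^{d/2-\eta}$ on bounded subsets of $(L^\infty\cap\dot H^{d/2})\times\dot H^\sigma$, and that $\|\Gamma(f,g)\|_{\mathcal H^s}\lesssim\|(f,g)\|_{\mathcal H^s}$ there.

The map $\Gamma$ commutes with translations and fixes $(u_0,u_1)$. Apply Lemma 7 on $I=\{0\}$ with $\phi^n=u_1^n+i\Delta u_0^n$. It shows that $(u_0^n,u_1^n)\to(u_0,u_1)$ in $\mathcal E$. In particular, these data lie in $\mathcal D$ for large $n$.

**Extension.** By (7.1) and Lemma 7, any convergent sequence of classical data in $\mathcal D$ gives a sequence $\Theta^n$ that is Cauchy in $X^\sigma\cap X^{\sigma-\eta}$, uniformly in $I$. With density, this gives the unique continuous extension. The Lipschitz bound and (1.2) pass to the limit.

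**The limit is a weak solution.** By this we mean that $u\in N$ a.e., that $u_t,\nabla^2u\in L^2_{loc}$ and $\nabla u\in L^4_{loc}$, and that
$$\iint u_t\cdot\partial_t(\pi(u)\Phi)-\Delta u\cdot\Delta(\pi(u)\Phi)\,dx\,dt=0\qquad\text{for all }\Phi\in C_c^\infty .$$
The approximating maps are bounded and converge in measure. Their gradients converge in $L^4_tL^{2d}_x$ by (5.1). It therefore suffices to show that $X^\sigma\subset L^2_{loc}(I\times\mathbb R^d)$.

For $d\ge4$ this is Sobolev embedding. For $d=3$, choose a time-independent Schwartz function $g$ with spectrum in $\mathcal A_0$ and $g(0)\ne0$. Lemma 4(b) with $\theta=3/2$ gives $\|f_jg\|_{L^2_{t,x}}\le C_I2^{-j/2}\|f_j\|_{X_j}$. The functions $f_jg$ with $j\ge4$ are almost orthogonal, and $\|f_{\le3}\|_{L^\infty_tL^2_x}\lesssim\|f\|_{X^{-1/2}}$. Hence $\|fg\|_{L^2_{t,x}}\le C_I\|f\|_{X^{-1/2}}$. Translating $g$ finishes the proof of (ii).

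### 7.4 Scattering

Scattering is preserved under limits in $C_b(\mathbb R;\mathcal H^{d/2})$. So we may assume that the data in $\mathcal D$ are classical.

Fix $k$. For disjoint intervals $J_n\subset[0,T]$, (4.3) gives
$$\sum_n\Big\|\int_{J_n}e^{-it\Delta}\mathcal L\psi_k\,dt\Big\|_2^2\lesssim\|\mathcal L\psi_k\|_{Y_k}^2 .$$
By (6.4), the right side is bounded independently of $T$. Hence $e^{-it\Delta}\psi_k(t)$ converges in $L^2$ as $t\to\infty$.

Next, $t\mapsto\|P_ku(t)\|_\infty$ is Lipschitz by energy conservation, and it lies in $L^4(0,\infty)$ by (6.4). So it tends to zero. The uniform bounds in $\mathcal H^{d/2\pm\eta}$ give $\|P_ku(t)\|_\infty\le C_u2^{-\eta|k|}$. Therefore, by (3.2),
$$\|u(t)-p\|_\infty+\|U(t)-\mathrm{Id}\|_\infty\lesssim\sum_k\|P_ku(t)\|_\infty\longrightarrow0 .$$
The Gagliardo–Nirenberg inequality gives $\|\nu\|_2\lesssim\|u-p\|_\infty\|\Delta u\|_2\to0$. Also $\|\psi\|_2$ is bounded by the energy. Thus $\|\Theta(t)-\psi(t)\|_2\to0$ by (3.4).

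So each $e^{-it\Delta}\Theta_k(t)$ converges in $L^2$. By (6.4), $\sum_k2^{2\sigma k}\sup_t\|\Theta_k(t)\|_2^2<\infty$. Hence $e^{-it\Delta}\Theta(t)$ converges in $\dot H^\sigma$ to some $\phi$. The function $u^+=\Delta^{-1}\operatorname{Im}e^{it\Delta}\phi$ is the required free solution. ∎

## 8. Proof of Theorem 2

Let $d=3$ and suppose $T_*<\infty$. In this section constants may depend on the conserved energy. Since $u$ is bounded, the Gagliardo–Nirenberg and Sobolev inequalities give
$$\|z\|_2+\|\psi\|_2+\|\nabla u\|_6\lesssim1 .$$

**Step 1: bounds for the gauge.** At a fixed time put $c(h)=\sum_k2^{-|k-h|/2}\|\Theta_k\|_2$. Then $\int c^2\,dh\lesssim1$. Bernstein's inequality gives
$$2^{h/2}\|\dot v^h\|_\infty+2^{3h/2}\|\dot v^h\|_3+2^{-h/2}\|\nabla v^h\|_\infty+2^{-3h/2}\|\partial_tv^h\|_\infty\lesssim c(h).$$
The representations (3.5) and the symbol bounds require no smallness. Together with (5.2), they yield
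$$\|A\|_\infty+\|\nabla A\|_3+\|A_0\|_3+\sum_k2^k\|P_kU\|_\infty^2\lesssim\int c^2\,dh\lesssim1 .\tag{8.1}$$
In particular, every $G$ in (3.4) is bounded in $L^3$ or in $L^\infty$. Write $A\cdot\nabla\psi=\operatorname{div}(A\psi)-(\operatorname{div}A)\psi$. Since $L^{6/5}\subset H^{-1}$, we get
$$\|\mathcal L\psi(t)\|_{H^{-1}}\lesssim1 .$$

**Step 2: a space-time bound.** Fix $0<T<T_*$ and $k\ge0$. Divide $[0,T]$ into $2^k$ equal intervals $J$. On each $J$ apply the endpoint Strichartz estimate, starting from a time where $\|\psi_k\|_2$ is smallest. This gives
$$\|\psi_k\|_{L^2(J;L^6)}^2\lesssim|J|^{-1}\|\psi_k\|_{L^2(J;L^2)}^2+|J|\,\|\mathcal L\psi_k\|^2_{L^2(J;L^2)} .$$
Multiply by $2^{-k}$ and sum over $J$ and $k$. Using $\|\psi_k\|_\infty\lesssim2^{k/2}\|\psi_k\|_6$ and Step 1, we obtain
$$\int_0^T\sum_{k\ge0}2^{-2k}\|\psi_k\|_\infty^2\,dt\lesssim1+T^2 .$$

We transfer this bound to $\Theta=U\psi+i\nu$. Splitting $U$ at frequency $2^{k-4}$ and using Bernstein gives
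$$2^{-k}\|\Theta_k\|_\infty\lesssim2^{-k}\sum_{|l-k|\le2}\|\psi_l\|_\infty+2^{k/2}\sum_{j>k-4}\|P_jU\|_\infty\,\|\psi\|_2+\|P_k\nabla\nu\|_{3/2}.$$
The second term is bounded in $\ell^2_k$ by (8.1). So is the third, by the Littlewood–Paley inequality and $\|\nabla\nu\|_{3/2}\lesssim\|\nabla u\|_6\|z\|_2$. Consequently
$$\beta(t)^2:=1+\sum_{k\ge0}2^{-2k}\|\Theta_k(t)\|_\infty^2\quad\text{satisfies}\quad\int_0^{T_*}\beta^2\,dt<\infty .\tag{8.2}$$

**Step 3: covariant energies.** For $n=1,2$, let $D^n\Psi$ be the array of all spatial covariant derivatives of order $n$. Put
$$E_n=(1+\|D^n\Psi\|_2^2)^{1/2},\qquad Z_n=1+\|\nabla^nz\|_2,$$
using the Hilbert norm in $E_n$. Give $\nabla^ju$ the weight $j$ for $j\ge1$, and give $\nabla^ju_t$ the weight $j+2$ for $j\ge0$. A *monomial* is $F(u)$ times a product of such factors.

Both $D^n\Psi-\nabla^n\Theta$ and $\nabla^n(\nabla u\otimes\nabla u)$ are sums of monomials of weight $n+2$ with at least two factors. Their $L^2$ norms are therefore bounded by
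$$\|\nabla u\|_6\|z\|_3\lesssim Z_1^{1/2}\quad(n=1),\qquad\|\nabla u\|_6\|\nabla z\|_3+\|z\|_4^2\lesssim Z_2^{3/4}\quad(n=2).$$
Here we used Sobolev embedding and interpolation with $\|z\|_2\lesssim1$. Both exponents are less than one, so $E_n\sim Z_n$.

Now apply $D^n$ to (3.1). Each commutator contains a curvature term, which supplies two factors. Hence $(D_t-iD_jD_j)D^n\Psi$ is a sum of monomials of weight $n+4$ with at least three factors. Since $\omega$ is real and antisymmetric, integration by parts gives
$$\begin{aligned}E_1'&\lesssim\big\||\nabla u|^2|\nabla z|+|\nabla u||z|^2\big\|_2,\\ E_2'&\lesssim\big\||\nabla u|^2|\nabla^2z|+|\nabla u||z||\nabla z|+|z|^3\big\|_2 .\end{aligned}\tag{8.3}$$

**Step 4: conclusion.** For $k<0$ we have $2^{-k}\|\Theta_k\|_\infty\lesssim1$. So the refined Sobolev inequality gives $\|u_t\|_4^2+\|\nabla^2u\|_4^2\lesssim\beta Z_1$. Also $\|\nabla u\otimes\nabla u\|_4^2\lesssim\|\nabla u\|_\infty\|\nabla u\|_6^3$. Thus (8.3) gives
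$$E_1'\lesssim(\beta^2+\|\nabla u\|_\infty^2)E_1 .$$
Splitting $\nabla u$ at frequencies $1$ and $2^n$, for any $n\ge1$, gives
$$\|\nabla u\|_\infty\lesssim1+\sqrt n\,\beta+2^{-n/2}Z_1 .$$
Choose $n$ with $2^{n/2}\sim Z_1$. Then
$$E_1'\lesssim\beta^2E_1\log(2+E_1).$$
By (8.2) and Gronwall's inequality, $E_1$ is bounded on $[0,T_*)$.

It follows that $\|\nabla u\|_\infty$, $\|z\|_3$ and $\|z\|_6$ are bounded there. Since $\||z||\nabla z|\|_2\le\|z\|_3\|\nabla z\|_6$, the second inequality in (8.3) becomes $E_2'\le C_uE_2$. So $E_2$ is bounded, and $u_t$ is bounded in $H^2\subset L^\infty$. This contradicts the blow-up criterion. Hence $T_*=\infty$. ∎

## 9. The bound (1.2) fails for $d\le2$

Let $d\le2$ and $N=\mathbb S^1$. Take a nonzero real $\varphi\in C_c^\infty$ and the data $u_0=(\cos\lambda\varphi,\sin\lambda\varphi)$, $u_1=0$. These data are arbitrarily small as $\lambda\to0$.

The local theory and (2.1) remain valid. By Duhamel's formula, $\widehat{u_t}(t,\cdot)$ is continuous and
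$$\widehat{u_t}(t,0)=\int_0^t\int(u_{tt}+\Delta^2u)\,dx\,dt' .$$
At time zero the integrand is $(u_0\cdot\Delta^2u_0)u_0$. The integral of its first component is $\lambda^2\|\Delta\varphi\|_2^2+O(\lambda^4)$, which is nonzero for small $\lambda\ne0$. So $\widehat{u_t}(t,0)\neq0$ for small $t>0$.

When $d\le2$, the weight $|\xi|^{d-4}$ is not integrable at the origin. Thus $u_t(t)\notin\dot H^{d/2-2}$, and the solution leaves the critical space immediately.

## References

- [BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
- [BG] H. Brezis, T. Gallouet, Nonlinear Schrödinger evolution equations, *Nonlinear Anal.* 4 (1980).
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds, *Amer. J. Math.* 126 (2004).
- [BIKT] I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, Global Schrödinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces, *Ann. of Math.* 173 (2011).
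- [CK] M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001).
- [HLS] S. Herr, T. Lamm, R. Schnaubelt, Biharmonic wave maps into spheres, arXiv:1812.03718.
- [HLSS] S. Herr, T. Lamm, T. Schmid, R. Schnaubelt, Biharmonic wave maps: local wellposedness in high regularity, *Nonlinearity* 33 (2020); arXiv:1903.01813.
- [IT] M. Ifrim, D. Tataru, Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions, arXiv:2404.09970.
- [KT] M. Keel, T. Tao, Endpoint Strichartz estimates, *Amer. J. Math.* 120 (1998).
- [PV] F. Planchon, L. Vega, Bilinear virial identities and applications, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).
- [S1] T. Schmid, Global results for a Cauchy problem related to biharmonic wave maps, *Pure Appl. Anal.* 6 (2024), 657–691; arXiv:2102.12881.
- [S2] T. Schmid, Energy bounds for a fourth-order equation in low dimensions related to wave maps, arXiv:2102.12866.
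- [ST] J. Sterbenz, D. Tataru, Energy dispersed large data wave maps in $2+1$ dimensions, *Comm. Math. Phys.* 298 (2010).
- [T] T. Tao, Global regularity of wave maps I and II, arXiv:math/0010068 and arXiv:math/0011173.
- [WZ] S. Wang, Y. Zhou, Periodic Schrödinger map flow on Kähler manifolds, arXiv:2302.09969.
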